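\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\K}{\mathbf K}
\newcommand{\1}{\mathbf 1}
\newcommand{\TT}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fluct}{\operatorname{fluct}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dn}[1]{\|#1\|_\nabla}

\begin{document}

\title{Fluctuations of random normal matrices with an arbitrary droplet}
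\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the fluctuations of smooth linear statistics of random normal
matrices for every potential which is real analytic near the droplet and
strictly subharmonic on the coincidence set. The droplet may have several
components, cusps and double points, and there may be outposts of any shape.
The fluctuations split into a Gaussian free field and an independent part,
given by an explicit theta series, which records how the eigenvalues are shared
between the components and the outposts. For droplets with Lipschitz boundary
and no outposts, we also obtain the centered limit theorem for $C^2$ potentials
and all test functions of finite Dirichlet energy.
\end{abstract}

\maketitle

The eigenvalues of a large random normal matrix fill out a compact set $S$, the
droplet. Ameur, Hedenmalm and Makarov \cite{AHM} found the correction to the
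expectation of a smooth linear statistic, and showed that the fluctuations are
those of a Gaussian free field. They assumed that $\pa S$ is a single analytic
Jordan curve, and left open what happens when $S$ is disconnected or has
singular boundary points.

In this paper the assumption on $\pa S$ is removed altogether. Cusps and double
points turn out to have no effect on the limit. Additional components
contribute a Riemann theta function, and outposts contribute a gas of finitely
many particles which interact through the Green function of the complement of
$S$.

The proof has two main ingredients. Ward identities determine the cumulant
generating function up to a function of finitely many variables. A local
computation, in which one particle is traded for a smeared unit charge, shows
that this function is periodic. Periodicity, together with convexity and the
fact that particle numbers are integers, then identifies it.

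\subsection*{General notation}
$B(a,r)$ is an open disk, $\hat\C$ is the Riemann sphere, and
$\Delta=4\pa\bp$. Integrals are with respect to area unless another measure is
shown, and $\mu(f)=\int f\,d\mu$. The symbol $\lesssim$ denotes inequality up
to a constant independent of $n$, for large $n$. The class of test functions is
$\TT=C^\infty(\hat\C,\R)$, which contains the real functions in
$C_0^\infty(\C)$. We put
\[
\langle f,g\rangle=\frac1{4\pi}\int_\C\nabla f\cdot\nabla g,\qquad
\dn f^2=\langle f,f\rangle .
\]

\section{Random normal matrix ensembles}

\subsection{The eigenvalues and the droplet}
Let $Q:\C\to\R\cup\{+\infty\}$ be lower semicontinuous and finite on some open
set, with $\liminf_{z\to\infty}Q(z)/\log|z|>1$. The eigenvalues
$\lambda_1,\dots,\lambda_n$ have joint density proportional to
\[
\prod_{i<j}|\lambda_i-\lambda_j|^2\prod_je^{-2nQ(\lambda_j)}.
\]
Let $\sigma$ be the equilibrium measure, $S$ its support,
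$\Omega=\hat\C\setminus S$, and $\delta(z)=\dist(z,\pa S)$. We study
\[
\Tr f=\sum_jf(\lambda_j),\qquad \fluct_nf=\Tr f-n\sigma(f),\qquad
F_n(f)=\log\E\,e^{\fluct_nf}.
\]
The obstacle function is $\check Q(z)=\int\log|z-w|\,d\sigma(w)+\text{const}$,
normalized so that $\check Q=Q$ quasi-everywhere on $S$. Put $R=Q-\check Q$.
The \emph{coincidence set} $S^*=\{R\le0\}$ is compact and contains $S$. The
components of $\Gamma=S^*\setminus S$ are called \emph{outposts}.

\subsection{Assumptions on the potential}
We use two conditions.

\smallskip
\noindent(A1) $Q$ is real analytic in a neighborhood of $S$.

\noindent(A2) $Q$ is $C^2$ in a neighborhood of $S^*$, and $\Delta Q>0$ on
$S^*$.
\smallskip

\noindent When $S^*=S$, these are the first two of the three assumptions in
\cite{AHM}. Under (A2) it is known \cite{ST,HM} that $R\ge0$,
$\check Q\in C^{1,1}(\C)$, and $\sigma$ has density
$\frac1{2\pi}\Delta Q\,\1_S$. The growth condition gives
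$R\gtrsim\log(2+|z|)$ outside any neighborhood of $S^*$. We write
$L=\log\Delta Q$.

\subsection{Harmonic extensions and the theta function}
By Proposition \ref{geom} below, $S$ has finitely many components
$S_0,\dots,S_m$. Let $f^S$ be the function which equals $f$ on $S$ and solves
the Dirichlet problem in $\Omega$. Fix $\chi_j\in\TT$ equal to $1$ near $S_j$
and to $0$ near $S\setminus S_j$. Put $\omega_j=\chi_j^S$,
$\chi=(\chi_j)_1^m$ and $\omega=(\omega_j)_1^m$. Define
\[
\nu(f)=\frac1{8\pi}\int_\C(\1_S+L^S)\,\Delta f,\qquad
b(f)=\big(\langle f,\omega_j\rangle\big)_{j=1}^m,\qquad
T=\big(\langle\omega_j,\omega_k\rangle\big)_{j,k=1}^m .
\]
The matrix $T$ is positive definite. With $\ell(f)=T^{-1}b(f)$ we have the
orthogonal decomposition $f^S=f^\circ+\ell(f)\cdot\omega$. Finally, put
\[
\theta(\xi)=\sum_{x\in\Z^m}e^{-\frac12(x-\xi)\cdot T^{-1}(x-\xi)},\qquad
\xi_n=n\sigma(\chi)+\nu(\chi)
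=\Big(n\sigma(S_j)-\tfrac12\langle L^S,\omega_j\rangle\Big)_{j=1}^m,
\]
with $\theta=1$ if $m=0$. Let $X(\xi)$ be the \emph{discrete Gaussian} vector
in $\Z^m$ whose probabilities are proportional to the terms of $\theta(\xi)$.
Completing the square gives
\begin{equation}\label{dg}
\E\,e^{t\cdot(X(\xi)-\xi)}=e^{\frac12t\cdot Tt}\,\theta(\xi+Tt)/\theta(\xi).
\end{equation}

\subsection{Main results}
We begin with the case without outposts.

\begin{thm}\label{T1}
Assume \textup{(A1)}, \textup{(A2)} and $S^*=S$. Then for every $f\in\TT$,
\begin{equation}\label{main}
F_n(f)=\nu(f)+\frac12\dn{f^S}^2
+\log\frac{\theta(\xi_n+b(f))}{\theta(\xi_n)}+o(1),\qquad n\to\infty .
\end{equation}
\end{thm}

Apply \eqref{main} to the multiples of $f$, along subsequences where $\xi_n$
converges modulo $\Z^m$. By \eqref{dg} we obtain the following corollary, in
which $\mathcal N$ is a standard normal variable independent of $X(\xi_n)$.

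\begin{cor}\label{C1}
Under the same assumptions, the L\'evy distance between $\fluct_nf$ and
\[
\nu(f)+\dn{f^\circ}\,\mathcal N+\ell(f)\cdot\big(X(\xi_n)-\xi_n\big)
\]
tends to zero, as does the difference between their moments of any given order.
In particular,
$\E\fluct_nf=\nu(f)+\ell(f)\cdot(\E X(\xi_n)-\xi_n)+o(1)$. If $S$ is connected,
then $\fluct_nf\to N(\nu(f),\dn{f^S}^2)$, whatever the singularities of
$\pa S$.
\end{cor}

When $\pa S$ is an analytic Jordan curve, the last statement combines Theorems
1.1 and 1.2 of \cite{AHM}. (The 2011 preprint has $1/2\pi$ in place of
$1/4\pi$ in the variance. The perturbation $Q-h/n$ used there corresponds to
$e^{2\Tr h}$, which accounts for the factor.)

Now allow outposts. Let $G$ be the Green function of $\Omega$, extended by zero
to pairs of points which are not in the same component of $\Omega$. Define
$r_\Omega$ by $\log r_\Omega(y)=\lim_{z\to y}(G(z,y)+\log|z-y|)$. The set
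$\Gamma$ is compact, disjoint from $S$ and of finite length (Proposition
\ref{geom} and Lemma \ref{laplace}). With $ds$ the length measure on $\Gamma$,
put $d\tau=e^{(L^S-L)/2}\,ds/(2\pi r_\Omega)$ and
\[
\Theta(\xi,g)=\sum_{k=0}^\infty\frac1{k!}\int_{\Gamma^k}
\theta\Big(\xi-\sum_i\omega(y_i)\Big)\prod_{i<j}e^{-2G(y_i,y_j)}
\prod_ie^{g(y_i)}\,d\tau(y_i).
\]
The series converges because $G\ge0$ and $\theta$ is bounded.

\begin{thm}\label{T2}
Assume \textup{(A1)} and \textup{(A2)} only. Then for every $f\in\TT$,
\[
F_n(f)=\nu(f)+\frac12\dn{f^S}^2
+\log\frac{\Theta(\xi_n+b(f),\,f-f^S)}{\Theta(\xi_n,0)}+o(1).
\]
\end{thm}

In particular, outposts of length zero have no effect. Our last result concerns
rough potentials and test functions.

\begin{thm}\label{T3}
Assume \textup{(A2)} and $S^*=S$, and suppose that $S$ is the closure of an
open set with Lipschitz boundary. Then $\Var\Tr f\lesssim\dn f^2$ uniformly for
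real $f\in H^1(\hat\C)$. Moreover, there are $\xi_n'\in\R^m$ such that for each
such $f$ the L\'evy distance between
\[
\Tr f-\E\Tr f\qquad\text{and}\qquad
\dn{f^\circ}\,\mathcal N+\ell(f)\cdot\big(X(\xi'_n)-\E X(\xi'_n)\big)
\]
tends to zero. If \textup{(A1)} holds too, one can take $\xi_n'=\xi_n$.
\end{thm}

\subsection{Comments}

\subsubsection*{(a) Related work}
The Ginibre case is due to Rider and Vir\'ag \cite{RV}, and test functions
supported in the bulk were treated in \cite{AHM2,Be}. Lebl\'e and Serfaty
\cite{LS} and Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY} extended the
theorem of \cite{AHM} to all temperatures and to data of finite smoothness,
with test functions of class about $C^4$. Both papers require a regular
boundary. Several components are allowed in \cite{LS}, but only for test
functions subject to flux conditions, which amount to $b(f)=0$.

Discrete Gaussian and Heine distributions were discovered for radial potentials
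by Ameur, Charlier and Cronvall \cite{ACC1,ACC2}. The closest work to ours is
that of Ameur and Cronvall \cite{AC}. They treat one ring-shaped gap, or one
outpost, when the outer curve is a level curve of the Green function of the
exterior of the inner curve and $\Delta Q$ satisfies a compatibility condition.
See \cite{AJ,N} for further results on outposts. Theorems \ref{T1} and
\ref{T2} need no such conditions. Theorem \ref{T2} also confirms, under (A1)
and (A2), the conjecture of \cite{ACC2,AC} that outposts of capacity zero
attract no particles. For comparison, let $S$ be the unit disk and
$\Gamma=\{|y|=\rho\}$, with $L^S-L=-2c$ and $g=s$ constant on $\Gamma$.
Cauchy's determinant formula gives
$\Theta=\prod_{j\ge1}(1+e^{s-c}\rho^{1-2j})$, which is the Heine law of
\cite{AC}. For the one-dimensional multi-cut theory, see \cite{Sh,BG}.

Several of our tools are borrowed. The use of Ward identities for perturbed
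potentials, and the vector field in Section \ref{S3}, come from \cite{AHM},
which builds on Johansson \cite{J}. The $\bp$-estimates are of the kind used in
\cite{AHM1,Be}. Exterior bounds of order $\sqrt n$ are known for regular
boundaries \cite{AC1}. The local treatment of an inserted charge in Section
\ref{S4} is related in spirit to the work \cite{BDHK} on Fisher--Hartwig
singularities.

\subsubsection*{(b) What is not covered}
The proofs use the determinantal structure, so they say nothing about other
temperatures, and they do not allow zeros of $\Delta Q$ on $S^*$. The class
$H^1$ in Theorem \ref{T3} is the largest for which the limit has the stated
form, but we do not reach it when $\pa S$ is singular. For $C^2$ potentials we
do not compute $\xi_n'$.

\subsubsection*{(c) Droplets and potential theory}
Cusps and double points do occur under our assumptions; see \cite{AKMW}. All we
need is that they are of finite order.

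\begin{prop}\label{geom}
Assume \textup{(A1)} and \textup{(A2)}. Then $\Gamma$ is compact and disjoint
from $S$. The interior of $S$ has finitely many components, their closures
cover $S$, and $\{\delta<t\}$ has area $O(t)$ as $t\to0$. There are a finite
set $\Sigma\subset\pa S$ and constants $c,M>0$ such that, for small $t$ and
$r$:
\begin{enumerate}
\item[(i)] $R\ge c\,\delta^M$ in $\Omega$ near $S$.
\item[(ii)] Two points with $\delta\ge t$ in the same component of $\Int S$ are
joined by a path of bounded length on which $\delta\ge ct^M$.
\item[(iii)] If $p\in\pa S$ and $\dist(p,\Sigma)\ge r/2$, there is a conformal
map $\gamma$ of $B(0,\rho)$, $\rho=cr^M$, with $\gamma(0)=p$ and
$|\gamma'(0)|=1$, such that $\gamma^{-1}(\Omega)$ is the upper half-disk. On
that half-disk $\pa R(\gamma(\zeta))=A(\zeta)\im\zeta$. The functions
$\gamma,1/\gamma',A,1/A$ and each of their derivatives are bounded by powers of
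$1/r$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Sakai's theorem \cite{Sa}. Let $U$ be open and $p\in\pa U$. Suppose that
near $p$ there is a function holomorphic in $U$, continuous in $\bar U$, and
equal to $\bar z$ on $\pa U$. Then, near $p$, either the complement of $U$ lies
in an analytic arc, or $U$ consists of one or two images of an upper half-disk
under maps $\gamma_0$ with the following properties: $\gamma_0$ is holomorphic
about $0$, $\gamma_0(0)=p$, $\gamma_0$ is univalent on the closed half-disk,
and it maps the diameter into $\pa U$. In the second case $p$ is a regular
point, a cusp pointing into $U$ (where $\gamma_0'$ has a simple zero), or a
double point (where two distinct regular arcs are tangent).

Let $p\in\pa S$ and $U=\C\setminus S^*$. Since $\Delta\check Q=\Delta Q>0$ in
$\Int S^*$, we have $\Int S^*\subset S$, so $p\in\pa U$. Let $Q(z,w)$ be the
holomorphic function with $Q(z,\bar z)=Q(z)$. By the implicit function theorem,
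the equation $\pa_1Q(z,w)=\pa\check Q(z)$ defines a function $w(z)$ as in
Sakai's theorem. As $S$ has positive area in every neighborhood of $p$, the
second case holds. Thus $S^*$ is the closure of its interior near $p$, and so
$S^*=S$ there.

Let $\Sigma$ be the set of cusps and double points. They are isolated, hence
finite in number. Near such a point, in suitable Euclidean coordinates, $S$
consists of one or two horns $\{y_-(x)\le y\le y_+(x)\}$. Here $y_\pm$ are
convergent series in $|x|^{1/2}$, with $y_\pm=O(|x|^{3/2})$ and
$y_+-y_-\gtrsim|x|^M$. This gives the statements preceding (i). It also gives
(ii), by following the midline of a horn.

On the upper half-disk we have
\begin{equation}\label{refl}
\pa\check Q(\gamma_0(\zeta))
=\pa_1Q\big(\gamma_0(\zeta),\overline{\gamma_0(\bar\zeta)}\big),
\end{equation}
because both sides are holomorphic and they agree on the diameter. Hence
$R\circ\gamma_0$ extends real analytically to a neighborhood of $0$. In the
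closed half-disk it vanishes only on the diameter, so \L ojasiewicz's
inequality gives (i). For (iii), restrict $\gamma_0$ to a disk about a real
point, of radius a high power of $r$, and rescale. Then \eqref{refl} holds for
$\gamma$, and subtracting it from $\pa_1Q(\gamma,\bar\gamma)$ gives the
factorization, with $|A|$ comparable to $\Delta Q$.
\end{proof}

\subsubsection*{(d) Organization of the paper}
In Sections \ref{S2} and \ref{S3} we compute expectations by means of Ward
identities. Section \ref{S4} treats the removal of a particle. Theorems
\ref{T1} and \ref{T2} are proved in Section \ref{S5}, and Theorem \ref{T3} in
Section \ref{S6}. The kernel estimates are proved in the appendix.

\section{Ward identities}\label{S2}

\subsection{Perturbed ensembles and their kernels}
In this subsection we assume (A2), and that $S$ has finitely many components,
each with an interior point. Let $N=n+k$ with $k\in\Z$ fixed, and let $h$ be a
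smooth real function on $\C$ with $|h|\le C\log(2+|z|)$. Put $\phi=2nQ-h$ and
\[
Z_N[h]=\frac1{N!}\int_{\C^N}\prod_{i<j}|\lambda_i-\lambda_j|^2
\prod_je^{-\phi(\lambda_j)} .
\]
The corresponding ensemble has expectation $\E_{N,h}$. It is determinantal, and
its kernel $\K(z,w)$ is that of the orthogonal projection $P$ of $L^2(\C)$ onto
$\{pe^{-\phi/2}:p\text{ a polynomial},\ \deg p<N\}$. We write $K(z)=\K(z,z)$.
All estimates below are uniform for $h$ in a bounded set, meaning that $C$ is
fixed and each derivative of $h$ is locally uniformly bounded.

\begin{lem}\label{dbar}
If $u\in W^{1,2}_{\rm loc}$, $u=O(|z|^{N-1})$ at infinity, and $\bp u=0$ a.e.\
off $S$, then
$\|(1-P)(ue^{-\phi/2})\|_2\lesssim n^{-1/2}\|e^{-\phi/2}\bp u\|_2$.
\end{lem}

\begin{lem}\label{ext}
If $\deg p<N$ and $\|pe^{-\phi/2}\|_2=1$, then
$|p|^2e^{-2n\check Q}\lesssim n(2+|z|)^C$ in $\C$. Off $S$, the factor $n$ may
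be replaced by $\sqrt n/\delta(z)$. Consequently $K\lesssim n$ in $\C$, and
\[
K(z)\lesssim\frac{\sqrt n}{\delta(z)}(2+|z|)^Ce^{-2nR(z)},\qquad z\notin S .
\]
\end{lem}

\begin{lem}\label{bulk}
We have $K/n\to\Delta Q/2\pi$ locally uniformly in $\Int S$. Suppose that $Q$
is $C^3$ near $S$, and let $\delta_n=n^{-1/2}\log n$. For $z\in S$ with
$\delta(z)\ge2\delta_n$, and with $c_z=\Delta Q(z)/2$,
\[
K(z)=\frac{nc_z}\pi\big(1+O(n^{-1/3})\big),\qquad
\int\Big|\frac{|\K(z,w)|^2}{K(z)}-\frac{nc_z}\pi e^{-nc_z|w-z|^2}\Big|\,d^2w
\lesssim n^{-1/6}.
\]
\end{lem}

\begin{lem}[Locality]\label{local}
Consider two such ensembles, possibly with different $Q$, $k$ and $h$. Let $B$
be a disk whose closure lies in the interiors of both droplets, and suppose
that $\Delta\phi=\Delta\phi'$ in a fixed neighborhood of $\bar B$. After
conjugating $P'$ by a unimodular function, the operator norm of
$\1_B(P-P')\1_B$ is $O(n^{-j})$ for every $j$.
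\end{lem}

\subsection{A bound for the potential field}
For the rest of this section we assume in addition that $S^*=S$, that $Q$ is
$C^\infty$ near $S$, and that $\{\delta<t\}$ has area $O(t)$. We take $N=n$ and
$h\in\TT$, and put
\[
d\nu_n^h=K\,d^2z-n\,d\sigma,\qquad U_n(z)=\int\log|z-w|\,d\nu_n^h(w).
\]
The measure $\nu_n^h$ has total mass zero. By Lemma \ref{bulk}, the set
$\{z\in S:\delta\ge2\delta_n\}$ carries all but $O(n^{2/3})$ of the mass of
$K$, and the total variation of $\nu^h_n$ is $O(n^{2/3})$.

\begin{lem}\label{logn}
We have $\|U_n\|_\infty\lesssim\log n$, and hence
$\int|\nabla U_n|^2\lesssim n^{2/3}\log n$.
\end{lem}

\begin{proof}
Let $z$ lie in a fixed large closed disk $B$. Put
$Y=\sum_j\log|z-\lambda_j|^2$, and let $\tilde\E$ be the expectation obtained
from $\E=\E_{n,h}$ by tilting with $e^Y$. By Jensen's inequality,
$\E Y\le\log\E e^Y\le\tilde\E Y$.

The tilted ensemble corresponds to the polynomials of degree at most $n$ which
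vanish at $z$. Its intensity is therefore $K+|e|^2-|e'|^2$, where $e,e'$ are
unit vectors in the range of the projection for $N=n+1$. By Lemma \ref{ext},
$|e|^2$ and $|e'|^2$ are $O(n)$ and decay rapidly at infinity. Thus
\[
\tilde\E Y-\E Y=\int\log|z-w|^2\,(|e|^2-|e'|^2)\,d^2w\lesssim\log n .
\]
Next, $\E e^Y=k(z)Z_{n+1}[h]/Z_n[h]$, where $k(z)$ is the supremum of
$|p(z)|^2$ over $\deg p\le n$ and $\|pe^{-\phi/2}\|_2=1$. Lemma \ref{ext} gives
$k(z)e^{-2n\check Q(z)}\lesssim n$, and we show in the appendix that
\begin{equation}\label{lower}
k(z)e^{-2n\check Q(z)}\gtrsim n^{-1},\qquad z\in B .
\end{equation}
Since $\E Y-2U_n(z)-2n\check Q(z)$ does not depend on $z$, we get
$U_n=c_n+O(\log n)$ on $B$, for some constant $c_n$.

Outside $B$, Lemma \ref{ext} shows that $U_n$ differs by $o(1)$ from the
bounded harmonic function with the same boundary values. As $U_n(\infty)=0$, we
have $c_n=O(\log n)$, and the first bound follows. The second follows from
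$\int|\nabla U_n|^2=-2\pi\nu_n^h(U_n)$.
\end{proof}

\subsection{Limit form of Ward's identity}
Let $v$ be a complex Lipschitz function supported in a fixed small neighborhood
of $S$. Write $[v]$ for the sum of its Lipschitz norm and its $C^2$ norm on
$\Int S$.

\begin{prop}\label{ward}
We have
\[
\frac4\pi\int_Sv\,\pa\bp Q\,\pa U_n-2\nu_n^h(v\,\pa R)
+\sigma\big(\tfrac12\pa v+v\,\pa h\big)=O(n^{-1/6}[v]).
\]
\end{prop}

\begin{proof}
Put $k_v(z,w)=(v(z)-v(w))/(z-w)$. The exact Ward identity
\cite[Proposition 2.1]{AHM} for the potential $Q-h/2n$ states that
\[
\frac12\iint k_v\,\big(K(z)K(w)-|\K(z,w)|^2\big)
+\int(\pa v+v\pa h-2nv\pa Q)K=0 .
\]
The Cauchy transform of $K$ is $2n\pa\check Q+2\pa U_n$, and $\pa R=0$ on $S$.
So the identity can be written as
\[
2n\sigma(v\pa U_n)-2n\nu_n^h(v\pa R)+\int(\pa v+v\pa h)K
=\frac12\iint k_v|\K|^2-2\nu_n^h(v\pa U_n).
\]
The last term on the right equals $\frac2\pi\int\bp v\,(\pa U_n)^2$, which is
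$O([v]n^{2/3}\log n)$ by Lemma \ref{logn}.

We have $|k_v|\le[v]$ everywhere. If $z\in S$, $\delta(z)\ge2\delta_n$ and
$|w-z|<\delta_n$, then
$k_v=\pa v(z)+\bp v(z)\,\overline{(w-z)}/(w-z)+O([v]\delta_n)$. Lemma
\ref{bulk} and the radial symmetry of the Gaussian now give
$\iint k_v|\K|^2=n\sigma(\pa v)+O([v]n^{5/6})$. Finally, replace $K$ by
$n\sigma$ on the left, at a cost $O([v]n^{2/3})$, and divide by $n$.
\end{proof}

Define
\[
V_n=U_n-\tfrac14(\1_S+L^S)+\tfrac12h^S .
\]
Taking $v=\alpha/\pa\bp Q$ and integrating by parts, we obtain
\begin{equation}\label{W1}
\int V_n\,\pa\alpha=O(n^{-1/6}\|\alpha\|_{C^2}),\qquad
\alpha\in C_0^\infty(\Int S).
\end{equation}
Suppose that $f\in\TT$ and that $\Delta f$ has compact support in one component
of $\Int S$. Since $\int\Delta f=0$, we can write $\Delta f=\re\pa\alpha$ with
$\alpha\in C_0^\infty(\Int S)$. As $V_n$ is real and
$2\pi\nu_n^h(f)=\int U_n\Delta f$, it follows that
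\begin{equation}\label{inner}
\nu_n^h(f)=\nu(f)+\langle f,h\rangle+o(1),\qquad
F_n(f)=\nu(f)+\tfrac12\dn f^2+o(1).
\end{equation}
The second formula comes from the first, because
$\frac d{dt}F_n(h+tf)=\nu_n^{h+tf}(f)$.

\section{The expectation for a singular boundary}\label{S3}

In this section we assume (A1), (A2) and $S^*=S$. For each component $D$ of
$\Int S$, let $\omega_D$ be equal to $\1_D$ in $\Int S$ and to the harmonic
measure of $\pa D$ in $\Omega$. Put
\[
J_D(f)=-\frac1{4\pi}\int\omega_D\,\Delta f,\qquad J(f)=(J_D(f))_D .
\]
Then $\sum_DJ_D(f)=0$ and $\sum_{D\subset S_j}J_D(f)=b_j(f)$. Because of double
points, one $S_j$ may contain several $D$.

\begin{prop}\label{mean}
If $f\in\TT$ and $J(f)=0$, then
$\nu_n^h(f)=\nu(f)+\langle f^S,h^S\rangle+o(1)$, uniformly for $h$ in bounded
subsets of $\TT$.
\end{prop}

\begin{proof}
We find constants $c_D=c_D(n,h)=O(\log n)$ such that
$\tilde V_n=V_n-\sum c_D\omega_D$ satisfies
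\begin{equation}\label{goal}
\int\tilde V_n\,\Delta f\to0\qquad\text{for every }f\in\TT .
\end{equation}
This is enough, since $2\pi\nu_n^h(f)=\int U_n\Delta f$. Note that
$|\tilde V_n|\lesssim\log n$ by Lemma \ref{logn}.

Put $r=(\log n)^{-4}$, and let $\rho$ be as in Proposition \ref{geom}(iii). We
call a quantity \emph{tame} if it is bounded by a power of $\log n$. A tame
multiple of a negative power of $n$ tends to zero, so we need not track tame
factors.

\smallskip\noindent\emph{Step 1: the interior.}
Let $V_n^\eps$ be a mollification of $V_n$ at scale $\eps=n^{-1/30}$. By
\eqref{W1}, $|\nabla V_n^\eps|\lesssim n^{-1/6}\eps^{-4}=\eps$ at the points of
$S$ where $\delta>\eps$. Let $t=C\eps^{1/M}$ with $C$ large. By Proposition
\ref{geom}(ii), there are constants $c_D=O(\log n)$ such that
$V_n^\eps=c_D+O(\eps)$ on $D_t=\{z\in D:\delta\ge t\}$. For Lipschitz $\alpha$,
the mollification of $\alpha\1_{D_t}$ differs from $\alpha\1_D$ by
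$O(t\|\alpha\|_{\rm Lip})$ in $L^1$. Hence, for some $c>0$,
\begin{equation}\label{step1}
\int_S\tilde V_n\,\alpha=O(n^{-c}\|\alpha\|_{\rm Lip}).
\end{equation}

\noindent\emph{Step 2: the regular arcs.}
Let $\varphi$ be a function of tame $C^3$ norm which vanishes on $\pa S$ and is
compactly supported in one of the charts of Proposition \ref{geom}(iii).
Following \cite{AHM}, put
\[
v=\bp\varphi/\pa\bp Q\ \text{ on }S,\qquad v=\varphi/\pa R\ \text{ on }\Omega .
\]
By the factorization of $\pa R$, the second expression is $C^1$ up to the arc,
with tame norm. Applying $\bp$ to $v\,\pa R=\varphi$ shows that the two
expressions agree on the arc. Thus $[v]$ is tame.

The first two terms in Proposition \ref{ward} are $-2\nu_n^h(\varphi\1_S)$ and
$-2\nu_n^h(\varphi\1_\Omega)$. Therefore
\[
\nu_n^h(\varphi)=\tfrac14\sigma(\pa v)+\tfrac12\sigma(v\pa h)+O(n^{-1/7})
=\frac1{8\pi}\int_S(\Delta\varphi+\varphi\Delta L-2\varphi\Delta h)
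+O(n^{-1/7}).
\]
Since $\varphi=0$ on $\pa S$, Green's formula gives
$\int L^S\Delta\varphi=\int_S\varphi\Delta L$, the same identity for $h$, and
$\int\omega_D\Delta\varphi=0$. So $\int\tilde V_n\Delta\varphi=O(n^{-1/7})$.
Subtracting \eqref{step1} with $\alpha=\Delta\varphi$, we get, for some $c>0$,
\begin{equation}\label{step2}
\int_\Omega\tilde V_n\,\Delta\varphi=O(n^{-c}).
\end{equation}

\noindent\emph{Step 3: the singular points.}
Let $f\in\TT$ and $\varphi_0=f-f^S$. By \eqref{step1}, it remains to prove that
$\int_\Omega\tilde V_n\Delta\varphi_0\to0$. Let $\eta$ be a cutoff at scale $r$
which equals $1$ within distance $r$ of $\Sigma$ and vanishes beyond distance
$2r$.

The components of $S$ are nondegenerate continua, so Beurling's estimate for
harmonic measure \cite{GM} gives $|\varphi_0|\lesssim\delta^{1/2}$ in $\Omega$.
By Caccioppoli's inequality,
$\int_{\Omega\cap B(p,2r)}|\nabla\varphi_0|^2\lesssim r$ for $p\in\Sigma$.
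Hence $\int_\Omega|\Delta(\eta\varphi_0)|\lesssim r^{1/2}$, and
\[
\Big|\int_\Omega\tilde V_n\,\Delta(\eta\varphi_0)\Big|
\lesssim r^{1/2}\log n\to0 .
\]

Use a partition of unity at a scale comparable to $\rho$ to write
$(1-\eta)\varphi_0=\varphi_\infty+\sum_i\varphi_i$ in $\Omega$. Here
$\varphi_\infty$ is supported at distance $\gtrsim\rho$ from $S$, each
$\varphi_i$ is supported well inside a chart, and the number of terms is tame.
By the boundary Schauder estimates, each $\varphi_i$ has tame $C^3$ norm up to
the arc. It therefore extends across the arc to a function as in Step 2, and by
\eqref{step2} these terms contribute $o(1)$ in total. Finally,
$\int\tilde V_n\Delta\varphi_\infty=2\pi\int\varphi_\infty K\to0$ by Lemma
\ref{ext} and Proposition \ref{geom}(i). This proves \eqref{goal}.
\end{proof}

\section{Removal of a particle}\label{S4}

Ward's identity gives no information about the constants $c_D$. To get at them
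we move charge from one part of the droplet to another.

Let $B$ be a disk with center $a$ and $\bar B\subset\Int S$. Let $\mu$ be a
smooth probability measure, radial about $a$ and supported in $B$. Put
$\psi_\mu(z)=\int\log|z-w|^2\,d\mu(w)$. Then $\Delta\psi_\mu=4\pi\mu$, and
$\psi_\mu\ge\log|z-a|^2$ with equality off $B$. Define
\begin{equation}\label{An}
A_n(h,\mu)=\log\frac{Z_{N-1}[h+\psi_\mu]}{Z_N[h]}-\mu(2nQ-h).
\end{equation}
Let $\mu'$ be a second such measure, and put $\psi=\psi_\mu-\psi_{\mu'}\in\TT$.
Then $\sigma(\psi)=2\mu(Q)-2\mu'(Q)$. Using \eqref{An} twice with $N=n$, we
obtain the exact identity
\begin{equation}\label{twice}
F_n(h+\psi)-F_n(h)=A_n(h,\mu)-A_n(h+\psi,\mu')-\mu(h)+\mu'(h+\psi).
\end{equation}

\subsection{The cost of removal is local}

\begin{lem}\label{Aloc}
For two ensembles as in Lemma \ref{local}, the values of $A_n$ differ by
$o(1)$.
\end{lem}

\begin{proof}
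We have $K(a)=e^{-\phi(a)}Z_{N-1}[h+\log|\cdot-a|^2]/Z_N[h]$. Put
$\eta=1-|z-a|^2e^{-\psi_\mu}$. This function is supported in $B$, and
$0\le\eta\le1$. If $P_1$ is the projection for the ensemble
$(N-1,h+\psi_\mu)$, then
\[
A_n=\phi(a)-\mu(\phi)+\log K(a)-\log\det(1-\sqrt\eta\,P_1\sqrt\eta).
\]
The quantity $\phi(a)-\mu(\phi)$ depends only on $\Delta\phi$ in $B$, and
$K(a)/K'(a)\to1$ by Lemma \ref{bulk}.

By Lemma \ref{ext}, a unit vector in the range of $P_1$ has at most half of its
mass in $B(a,c/\sqrt n)$, if $c$ is small. Outside that disk
$1-\eta\gtrsim1/n$. So the eigenvalues of $\sqrt\eta P_1\sqrt\eta$ are at most
$1-c'/n$, and at most $N$ of them are nonzero. By Lemma \ref{local} and Weyl's
inequality, the eigenvalues for the two ensembles differ by $O(n^{-3})$. The
logarithms of the determinants thus differ by $O(1/n)$.
\end{proof}

\subsection{Computation of the cost}

\begin{prop}\label{remove}
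Assume \textup{(A1)}, \textup{(A2)} and $S^*=S$, and let
$\kappa=\frac12-\log(2\pi^{3/2})$. Then
\[
A_n(h,\mu)=\tfrac12\log n+\tfrac12\mu(L-\psi_\mu)+\kappa+o(1).
\]
\end{prop}

\begin{proof}
(a) \emph{Independence of $h$.} This step uses only the assumptions of Section
\ref{S2}. By Lemma \ref{Aloc} we may assume that $N=n$ and that $h$ is
supported in a slightly larger disk $B'$ with $\bar B'\subset\Int S$. Then
\[
A_n(h,\mu)-A_n(0,\mu)=\mu(h)
+\int_0^1\big(\E_{n-1,\,th+\psi_\mu}\Tr h-\E_{n,\,th}\Tr h\big)\,dt .
\]
Choose $\tilde\psi\in\TT$ equal to $\psi_\mu$ near $\bar B'$. By Lemma
\ref{local}, the first expectation is $\E_{n,\,th+\tilde\psi}\Tr h+o(1)$. By
\eqref{inner}, the integrand tends to $\langle h,\tilde\psi\rangle=-\mu(h)$. So
the right side is $o(1)$.

Put $A_n^*(\mu)=A_n(0,\mu)-\frac12\mu(L-\psi_\mu)$. For
$\psi=\psi_\mu-\psi_{\mu'}$ we have
\[
\nu(\psi)=\tfrac12(\mu-\mu')(L),\qquad
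\langle g,\psi\rangle=(\mu'-\mu)(g)\quad(g\in\TT).
\]
Hence \eqref{twice} becomes
\begin{equation}\label{twice2}
F_n(h+\psi)-F_n(h)=\nu(\psi)+\tfrac12\dn\psi^2+\langle h,\psi\rangle
+A_n^*(\mu)-A_n^*(\mu')+o(1).
\end{equation}

(b) \emph{Comparison with the Ginibre ensemble.} Take a small disk $B''$ whose
closure is disjoint from $\bar B$, and a measure $\mu'$ as above in $B''$.
Since $\sigma(\bar B)<1$, we can find a large closed disk $S'$ and a smooth
function $\varrho>0$ on $\C$ such that $\int_{S'}\varrho=2\pi$,
$\varrho=\Delta Q$ near $\bar B$, $\varrho=2$ near $\bar B''$, and $\varrho$ is
constant near $\pa S'$ and outside $S'$. Let
\[
Q'(z)=\frac1{2\pi}\int_{S'}\log|z-w|\,\varrho(w)\,d^2w+R'(z).
\]
Here $R'=0$ on $S'$, and outside $S'$ it is the radial solution of
$\Delta R'=\varrho$ with zero Cauchy data, which is positive. Then
$\Delta Q'=\varrho$, and $S'$ is both the droplet and the coincidence set of
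$Q'$.

The interior of $S'$ is connected, so \eqref{inner} applies to $\psi$ in the
$Q'$-ensemble. Comparing with \eqref{twice2} for $h=0$, we see that
$A_n^*(\mu)-A_n^*(\mu')\to0$ for $Q'$. By Lemma \ref{Aloc}, $A_n^*(\mu)$ for
$Q$ differs by $o(1)$ from $A_n^*(\mu')$ for the Ginibre potential centered at
the center of $B''$.

(c) \emph{The Ginibre ensemble.} It remains to treat $Q=|z|^2/2$ with $a=0$,
$N=n$ and $h=0$. Write $\psi_\mu=\Psi(t)$ with $t=|z|^2$. Then
$d\mu=(t\Psi')'dt$, and $\Psi=\log t$ for $t$ near and beyond $1$. The
monomials are orthogonal, so
\[
\frac{Z_{n-1}[\psi_\mu]}{Z_n[0]}=\frac{n^{n+1}}{\pi\,n!}
\prod_{i=1}^{n-1}\E\,e^{\Psi(\mathsf g_i/n)},
\]
where $\mathsf g_i$ is a Gamma variable with mean and variance $i$. By Taylor's
formula, the logarithm of the $i$th factor is the value at $t=i/n$ of
$\Psi+\frac t{2n}(\Psi''+\Psi'^2)$, up to $O(n^{-3/2})$. The logarithm of the
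product is therefore
\[
n\int_0^1\Psi\,dt-\frac{\Psi(0)}2+\frac12\int_0^1t(\Psi''+\Psi'^2)\,dt+o(1).
\]
Integration by parts shows that the first integral is $2\mu(Q)-1$ and the
second is $1+\Psi(0)-\mu(\psi_\mu)$. Stirling's formula now gives
\[
A_n=\tfrac12\log n-\tfrac12\mu(\psi_\mu)+\tfrac12-\tfrac12\log(2\pi^3)+o(1).
\]
As $L=\log2$, this is the assertion.
\end{proof}

\section{Proof of the main formula}\label{S5}

\subsection{A characterization of the discrete Gaussian}
Assume $S^*=S$. By Lemma \ref{ext}, the vector $\Tr\chi$ lies in $\Z^m$ with
probability tending to one.

\begin{lem}\label{theta}
Let $x_n\in\R^m$ and $\Phi_n(t)=\log\E\,e^{t\cdot(\Tr\chi-x_n)}$. Suppose that,
along some sequence of integers $n$, for all $t\in\R^m$ and all $j$,
\[
\Phi_n(t+T^{-1}e_j)-\Phi_n(t)\to t_j+\tfrac12(T^{-1})_{jj}.
\]
Then $\Phi_n(t)=\log\E\,e^{t\cdot(X(x_n)-x_n)}+o(1)$ along that sequence.
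\end{lem}

\begin{proof}
The convex functions $\Phi_n$ are bounded at each point of $T^{-1}\Z^m$, and
hence locally uniformly bounded. So every subsequence has a further one along
which $x_n\to x$ modulo $\Z^m$, and $\Tr\chi-x_n$ converges, with all
exponential moments, to a law $\mathsf p$ on $\Z^m-x$. By the hypothesis and
the uniqueness of Laplace transforms,
\[
\mathsf p(y)\,e^{(T^{-1}y)_j}=\mathsf p(y-e_j)\,e^{\frac12(T^{-1})_{jj}} .
\]
This says that $\mathsf p(y)e^{\frac12y\cdot T^{-1}y}$ is constant on
$\Z^m-x$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Put $\Pi_n(f)=F_n(f)-\nu(f)-\frac12\dn{f^S}^2$. It suffices to show that every
subsequence has a further one along which \eqref{main} holds.

\subsubsection*{(a) Periodicity}
For $h,f\in\TT$ we have
\begin{equation}\label{inv}
\Pi_n(h+f)=\Pi_n(h)+o(1)
\end{equation}
in two cases. The first is $J(f)=0$, where we integrate Proposition \ref{mean}
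along $h+tf$. The second is $f=\pm(\psi_\mu-\psi_{\mu'})$, where we use
\eqref{twice2}, Proposition \ref{remove} and $f^S=f$.

Choose a measure $\mu_D$ as in Section \ref{S4} in each component $D$ of
$\Int S$, and fix one component $D_0$. For $t$ in the hyperplane
$E=\{\sum_Dt_D=0\}$, put $f_t=\sum_Dt_D(\psi_{\mu_{D_0}}-\psi_{\mu_D})$. Then
$J(f_t)=t$. Let $q_n(t)=\Pi_n(f_t)$. By \eqref{inv},
\[
\Pi_n(f)=q_n(J(f))+o(1),\qquad q_n(t+e)=q_n(t)+o(1)
\]
for all integer points $e\in E$. Also $q_n(0)=0$, and
$q_n(t)+\frac12\dn{f_t}^2$ is convex. These convex functions are bounded at
each integer point of $E$, so they are locally uniformly bounded and
equicontinuous. Passing to a subsequence, we get a continuous periodic function
$q$ on $E$ such that
\begin{equation}\label{limit}
F_n(f)\to\nu(f)+\tfrac12\dn{f^S}^2+q(J(f)),\qquad f\in\TT .
\end{equation}

\subsubsection*{(b) Double points}
Let $E_0$ be the set of $t$ with $\sum_{D\subset S_j}t_D=0$ for every $j$. We
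claim that for each $t\in E_0$ there are $g_k\in\TT$ with $\dn{g_k}\to0$ and
$J(g_k)\to t$.

If not, the Hahn--Banach theorem gives a vector $c$ with $c\cdot t\ne0$ and
$|c\cdot J(g)|\le C\dn g$ for all $g\in\TT$. Then $W=\sum c_D\omega_D$ has
finite Dirichlet integral. If $\bar D$ and $\bar D'$ meet at a point $p$, every
small circle about $p$ meets both $D$ and $D'$. Therefore
\[
\int|\nabla W|^2\gtrsim|c_D-c_{D'}|^2\int_0^{r_0}\frac{dr}r,
\]
which forces $c_D=c_{D'}$. Since $S_j$ is connected, $c_D$ is the same for all
$D\subset S_j$. Thus $c\cdot t=0$, a contradiction.

The limit in \eqref{limit} is convex in $f$. Applying this to $f_s\pm g_k$ and
letting $k\to\infty$, we get
\[
2q(s)\le q(s+t)+q(s-t),\qquad s\in E,\ t\in E_0 .
\]
So $q$ is convex on every line parallel to $E_0$. Being bounded, it is constant
on these lines. Hence $q(J(f))=\tilde q(b(f))$, where $\tilde q$ is a
$\Z^m$-periodic function on $\R^m$ with $\tilde q(0)=0$.

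\subsubsection*{(c) Identification of the limit}
Take $f=t\cdot\chi$ in \eqref{limit}, and $x_n=\xi_n$ in Lemma \ref{theta}.
Then $\Phi_n(t)\to\frac12t\cdot Tt+\tilde q(Tt)$. Since $\tilde q$ is periodic,
the hypothesis of the lemma holds. By its conclusion and \eqref{dg},
$\tilde q(b)=\log(\theta(\xi_n+b)/\theta(\xi_n))+o(1)$ for each $b\in\R^m$.
Together with \eqref{limit}, this is \eqref{main}. \qed

\medskip
The $F_n$ are continuous convex functions on the Fr\'echet space $\TT$, and
they are pointwise bounded. By Baire's theorem they are equicontinuous. So
\eqref{main} holds uniformly on compact subsets of $\TT$.

\subsection{Outposts: proof of Theorem \ref{T2}}
Let $O$ be a small open neighborhood of $\Gamma$ whose closure does not meet
$S$.

\begin{lem}\label{laplace}
The set $\Gamma$ has finite length, and on $O$ the measures
$\sqrt n\,e^{-2nR}\,d^2z$ converge weakly to
$\sqrt{\pi/\Delta Q}\;ds|_\Gamma$.
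\end{lem}

\begin{proof}
Near a point of $\Gamma$, the function $R$ is $C^2$ with $\Delta R=\Delta Q>0$.
Choose coordinates in which $R_{yy}>0$. Then $\{R_y=0\}$ is a $C^1$ graph
$y=\beta(x)$, and it contains the nearby part of $\Gamma$. By Laplace's method,
$\sqrt n\int e^{-2nR}dy$ is bounded. It tends to $\sqrt{\pi/R_{yy}}$, with the
mass concentrating at $\beta(x)$, if $(x,\beta(x))\in\Gamma$, and to $0$
otherwise. Since $\nabla R=0$ on $\Gamma$, the Hessian annihilates $(1,\beta')$
at the non-isolated points of $\Gamma$. There $\Delta Q=R_{yy}(1+\beta'^2)$,
and the lemma follows by dominated convergence.
\end{proof}

Let $\hat Q$ be equal to $+\infty$ on $O$ and to $Q$ elsewhere, and let
$\hat Z$ denote its partition functions. It has the same $S$ and $\check Q$ as
$Q$, and no outposts. Fix a smaller neighborhood $O'$ of $\Gamma$ with
$\bar O'\subset O$.

By Lemmas \ref{ext} and \ref{laplace}, under $\E_{n,f}$ the expected number of
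particles in $O'$ is bounded, and the expected number in $O\setminus O'$ tends
to zero. Let $I_k$ be the part of $Z_n[f]$ which comes from configurations with
$k$ particles in $O'$ and none in $O\setminus O'$. Then
\begin{equation}\label{tight}
1-C/k_0-o(1)\le\frac1{Z_n[f]}\sum_{k\le k_0}I_k\le1 .
\end{equation}

For $y\in O'$, let $\psi_y$ be the potential $\psi_{\mu_y}$ of the translate
$\mu_y$ to $y$ of a fixed small radial bump, so small that $\mu_y$ is supported
in $O$. Fix $\mu$ as in Section \ref{S4}, supported in $S_0$. Put
$\Lambda_y=\psi_y-\psi_\mu$ and $\tilde f=f+\sum_{i=1}^k\Lambda_{y_i}\in\TT$.
Since $\psi_y=\log|\cdot-y|^2$ off $O$,
\[
I_k=\frac1{k!}\int_{(O')^k}\hat Z_{n-k}[\tilde f+k\psi_\mu]
\prod_{i<j}|y_i-y_j|^2\prod_ie^{-2nQ(y_i)+f(y_i)}\,d^2y_i .
\]
Apply Proposition \ref{remove} $k$ times, and then Theorem \ref{T1}. Uniformly
in the $y_i$, we get
\begin{align*}
\log\frac{\hat Z_{n-k}[\tilde f+k\psi_\mu]}{\hat Z_n[0]}
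&=k\Big(\mu\big(2nQ-\tilde f+\tfrac12L\big)+\tfrac12\log n+\kappa\Big)
-\frac{k^2}2\mu(\psi_\mu)\\
&\quad+n\sigma(\tilde f)+\nu(\tilde f)+\tfrac12\dn{\tilde f^S}^2
+\log\frac{\theta(\xi_n+b(\tilde f))}{\theta(\xi_n)}+o(1).
\end{align*}
We have $\Delta\Lambda_y=4\pi(\mu_y-\mu)$ and
$\Lambda_y^S=\log|\cdot-y|^2+2G(\cdot,y)-\psi_\mu$. Green's formula and the
mean value property give
\begin{gather*}
\sigma(\Lambda_y)=2\check Q(y)-2\mu(Q),\qquad
\nu(\Lambda_y)=\tfrac12\big(L^S(y)-1-\mu(L)\big),\qquad
b(\Lambda_y)=-\omega(y),\\
\mu(\Lambda_y)=\psi_\mu(y)-\mu(\psi_\mu),\qquad
\langle f^S,\Lambda_y^S\rangle=\mu(f)-f^S(y),\\
\langle\Lambda_y^S,\Lambda_{y'}^S\rangle
=\psi_\mu(y)+\psi_\mu(y')-\mu(\psi_\mu)-\log|y-y'|^2-2G(y,y').
\end{gather*}
For $y=y'$, the last two terms are to be read as $-2\log r_\Omega(y)$. When we
substitute, all terms involving $\mu$ cancel. The integrand of $I_k$ becomes
$(1+o(1))\,\hat Z_n[0]\,e^{n\sigma(f)+\nu(f)+\frac12\dn{f^S}^2}/\theta(\xi_n)$
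times
\[
\theta\Big(\xi_n+b(f)-\sum_i\omega(y_i)\Big)\prod_{i<j}e^{-2G(y_i,y_j)}
\prod_i\frac{e^{(f-f^S+L^S/2)(y_i)}}{2\pi^{3/2}r_\Omega(y_i)}\,
\sqrt n\,e^{-2nR(y_i)} .
\]
The factors other than $\sqrt ne^{-2nR}$ are bounded and equicontinuous in $y$.
By Lemma \ref{laplace}, the integral of this expression, divided by $k!$, is
the $k$th term of $\Theta(\xi_n+b(f),f-f^S)$ up to $o(1)$. The series for
$\Theta$ converges uniformly in $\xi$ and is bounded below. Letting
$n\to\infty$ and then $k_0\to\infty$ in \eqref{tight}, we conclude that
\[
\frac{Z_n[f]}{\hat Z_n[0]}=(1+o(1))\,e^{n\sigma(f)+\nu(f)+\frac12\dn{f^S}^2}\,
\frac{\Theta(\xi_n+b(f),f-f^S)}{\theta(\xi_n)} .
\]
Dividing by the same formula for $f=0$ completes the proof. \qed

\section{Test functions of finite energy}\label{S6}

We now prove Theorem \ref{T3}. Variances refer to $\E_{n,h}$, with $h$ in a
bounded subset of $\TT$. For complex $g$ we have
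\[
\E|\Tr g-\E\Tr g|^2=\tfrac12\iint|g(z)-g(w)|^2|\K(z,w)|^2
=\|(1-P)gP\|_{\rm HS}^2 .
\]
For real $f\in H^1(\hat\C)$, write
\[
f=f^\circ+\ell(f)\cdot\chi+f_0 .
\]
Then $f_0\in H_0^1(\Omega)$, and each term has Dirichlet norm $\lesssim\dn f$.

\subsection{The variance bound}
The function $f^\circ$ is harmonic in $\Omega$ and has zero flux around each
$S_j$, so it has a single-valued conjugate there. As $\pa S$ is Lipschitz, the
conjugate extends to $\hat\C$ with comparable energy. Thus $f^\circ=\re g$,
where $g$ is holomorphic in $\Omega$ and $\dn g\lesssim\dn f$. For any
$g\in H^1$ which is holomorphic in $\Omega$, we can apply Lemma \ref{dbar} to
$gp$ and sum over an orthonormal basis. This gives
\begin{equation}\label{hank}
\|(1-P)gP\|_{\rm HS}^2\lesssim\frac1n\int|\bp g|^2K\lesssim\int|\bp g|^2 .
\end{equation}

Since $\chi_j$ is Lipschitz, $\Var\Tr\chi_j\lesssim\|(1-P)zP\|^2_{\rm HS}$. The
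operator $(1-P)zP$ has rank one, and its norm is bounded by Lemma \ref{ext}. So
$\Var\Tr\chi_j\lesssim1$.

Next, $\Var\Tr f_0\le\int f_0^2K$. Let $z\in\Omega$ be close to $S$. The
Hessian of $Q$ is uniformly continuous near $S$, and that of $\check Q$ is
bounded and harmonic in $B(z,\delta(z))$. So, for a small fixed $\eps$, the
Hessian of $R$ is nearly constant in $B(z,\eps\delta(z))$. Its trace is
$\Delta Q$, and hence $\pa_e^2R\gtrsim1$ there for some direction $e$.

Let $W$ be the square centered at $z$ with side $l=\eps\delta(z)$ parallel to
$e$. On each segment of $W$ in the direction $e$ we have
\[
\int e^{-2nR}\lesssim n^{-1/2},\qquad
\sup f_0^2\le\int\big(2f_0^2/l+l|\nabla f_0|^2\big).
\]
By Lemma \ref{ext},
$\int_Wf_0^2K\lesssim\int_W(f_0^2/\delta^2+|\nabla f_0|^2)$. Sum over a cover
by such squares with bounded overlap, and use Hardy's inequality. Away from
$S$, use Lemma \ref{ext} and Poincar\'e's inequality. We get
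$\int f_0^2K\lesssim\dn{f_0}^2$, which completes the proof of the variance
bound. Approximating $f_0$ by functions supported in $\Omega$, we also see that
$\Var\Tr f_0\to0$.

\subsection{The Gaussian part}
We claim that
\begin{equation}\label{cov}
\Cov(\Tr f^\circ,\Tr\varphi)\to\langle f^\circ,\varphi\rangle,\qquad
\varphi\in\TT .
\end{equation}
It is enough to prove the same statement for $g$. By \eqref{hank} and density,
we may assume that $\bp g=\alpha\,\pa\bp Q$ with
$\alpha\in C_0^\infty(\Int S)$.

We work in $L^2(e^{-\phi})$, where $\bp^*u=-\pa u+u\pa\phi$ and
$\bp\bp^*=\bp^*\bp+\pa\bp\phi$. For a polynomial $p$ of degree less than $n$
and norm one, put $u=gp-\frac1{2n}\bp^*(\alpha p)$. Then
\[
2n\,\bp u=\alpha p\,\pa\bp h-\bp^*(p\,\bp\alpha).
\]
The right side has norm $O(\sqrt n)$, because
$\|\bp^*w\|^2=\|\bp w\|^2+\int\pa\bp\phi\,|w|^2e^{-\phi}$ for compactly
supported $w$. The function $\bp^*(\alpha p)$ is orthogonal to the polynomials.
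So Lemma \ref{dbar} gives
\[
\big\|(1-P)gp-\tfrac1{2n}\bp^*(\alpha p)\big\|\lesssim1/n .
\]
Pair this with $(1-P)\varphi p$ and sum over an orthonormal basis. By the
Cauchy--Schwarz inequality and the variance bound, the total error is
$O(n^{-1/2})$. Hence, by Lemma \ref{bulk},
\[
\Cov(\Tr g,\Tr\varphi)=\frac1{2n}\int\alpha\,\pa\varphi\,K+O(n^{-1/2})
\to\frac1\pi\int\bp g\,\pa\varphi=\langle g,\varphi\rangle .
\]
This proves \eqref{cov}.

Let $f\in\TT$ and $f_1=f-\ell(f)\cdot\chi=f^\circ+f_0$. The second derivatives
of $F_n$ are covariances, and $\langle f^\circ,\chi_j\rangle=0$. Integrating
\eqref{cov} twice, we obtain for every $t\in\R^m$
\begin{equation}\label{split}
F_n(t\cdot\chi+f)=F_n\big((t+\ell(f))\cdot\chi\big)+\E\fluct_nf_1
+\tfrac12\dn{f^\circ}^2+o(1).
\end{equation}

\subsection{The discrete part}
Take $\psi=\psi_\mu-\psi_{\mu'}$ with $\mu$ supported in $S_0$ and $\mu'$ in
$S_j$. Then $\ell(\psi)=T^{-1}e_j$. Since $t\cdot\chi$ is constant near both
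supports, \eqref{twice} and Lemma \ref{Aloc} give
\[
F_n(t\cdot\chi+\psi)-F_n(t\cdot\chi)=F_n(\psi)+t_j+o(1).
\]
Combining this with \eqref{split} for $f=\psi$, we find that
\[
F_n\big((t+T^{-1}e_j)\cdot\chi\big)-F_n(t\cdot\chi)=t_j+c_{n,j}+o(1),
\]
where $c_{n,j}$ does not depend on $t$. Define $\xi_n'$ by the linear equations
\[
\big(T^{-1}(\xi_n'-n\sigma(\chi))\big)_j=c_{n,j}-\tfrac12(T^{-1})_{jj}.
\]
Then Lemma \ref{theta} applies with $x_n=\xi_n'$. In particular,
$\E\Tr\chi-\E X(\xi_n')\to0$. Now \eqref{split} with $t=0$ gives the limit law
for $f\in\TT$. The variance bound extends it to $H^1(\hat\C)$, in which $\TT$
is dense. Under (A1), the same extension applies to Corollary \ref{C1}. \qed

\section*{Appendix: Estimates for the correlation kernel}

We use H\"ormander's estimate \cite[Section 4.2]{H} in the following form,
obtained from the smooth case by regularization. If $\Phi$ is subharmonic in
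$\C$ and $\pa\bp\Phi\ge\varrho$ for a positive function $\varrho$, then
$\bp w=g$ has a solution with
$\int|w|^2e^{-\Phi}\le\int|g|^2e^{-\Phi}/\varrho$, provided the right side is
finite.

\subsection*{Proof of Lemma \ref{dbar}}
Take $\Phi=2N\check Q+\frac12\log(1+|z|^2)$. Since $R\ge0$, and
$R\gtrsim\log|z|$ near infinity, we have $e^{-\phi}\lesssim e^{-\Phi}$ in $\C$.
On $S$ the two weights are comparable, and $\pa\bp\Phi\gtrsim n$ a.e. Solve
$\bp w=\bp u$. Then
$\|we^{-\phi/2}\|_2\lesssim n^{-1/2}\|e^{-\phi/2}\bp u\|_2$. Near infinity, $w$
is holomorphic and $|w|^2|z|^{-2N-1}$ is integrable. Hence $u-w$ is a
polynomial of degree less than $N$. \qed

\subsection*{Proof of \eqref{lower}}
Let $\mathcal P(\zeta)=n\check Q(z)+2n\pa\check Q(z)(\zeta-z)$, and let $\eta$
be a cutoff at scale $n^{-1/2}$ which equals $1$ near $z$. Since
$\check Q\in C^{1,1}$, we have $\re\mathcal P=n\check Q+O(1)$ on the support of
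$\eta$. Solve $\bp w=e^{\mathcal P}\bp\eta$ with the weight
\[
\Phi=2n\check Q+\log|\zeta-z|^2+\tfrac12\log(1+|\zeta|^2).
\]
Then $\int|w|^2e^{-\Phi}\lesssim n$, and this forces $w(z)=0$. Also
$e^{-\phi}\lesssim e^{-\Phi}$. So $p=\eta e^{\mathcal P}-w$ is a polynomial of
degree at most $n$, with $p(z)=e^{n\check Q(z)}$ and
$\|pe^{-\phi/2}\|_2^2\lesssim n$. \qed

\subsection*{Proof of Lemma \ref{ext}}
Within distance $4n^{-1/2}$ of $S$ we have $nR\lesssim1$, and $\phi$ is affine
up to $O(1)$ on disks of radius $n^{-1/2}$. The sub-mean value inequality gives
$|p|^2e^{-2n\check Q}\lesssim n$ there.

For the remaining points, choose $a_j\in\Int S_j$ and $s_j\in[0,1)$ with
$2N\sigma(S_j)+s_j\in\Z$. A closed curve in $\C\setminus S$ has constant
winding number on each $S_j$. So there is a single-valued holomorphic function
$u$ in $\C\setminus S$ with
\[
|u|=|p|^2e^{-2N\check Q}\prod_j|z-a_j|^{-s_j},
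\]
and $u(\infty)=0$. Let $\eta$ vanish within distance $n^{-1/2}$ of $S$ and
equal $1$ beyond distance $2n^{-1/2}$, with $|\nabla\eta|\lesssim\sqrt n$. On
the support of $\nabla\eta$ we have $|u|\lesssim|p|^2e^{-\phi}$. If
$\dist(z,S)\ge4n^{-1/2}$, the Cauchy--Pompeiu formula gives
\[
|u(z)|\le\frac1\pi\int\frac{|u\,\bp\eta|}{|z-w|}\,d^2w
\lesssim\frac{\sqrt n}{\delta(z)} .
\]
This proves the bounds for $p$. Those for $K$ follow by taking the supremum
over $p$. \qed

\subsection*{Proof of Lemma \ref{bulk}}
Write $c=c_z$, and let $B(z,2r)\subset S$. On this disk, Taylor's formula gives
$\phi(w)=2\re\mathcal P(w)+nc|w-z|^2+O(\eps_0)$, where $\mathcal P$ is a
holomorphic quadratic polynomial with $2\re\mathcal P(z)=\phi(z)$. Put
$\eps=\eps_0+e^{-ncr^2/4}$. For $Q\in C^2$ we can make $\eps\to0$ by letting
$r\sqrt n\to\infty$ slowly. For $Q\in C^3$, the choice $r=\delta_n$ gives
$\eps\lesssim n^{-1/3}$.

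If $u$ is holomorphic in $B(z,r)$, then by radial symmetry
\begin{equation}\tag{A.1}\label{pyth}
\int_{B(z,r)}|ue^{\mathcal P}|^2e^{-\phi}\ge(1-C\eps)
\Big(\frac\pi{nc}|u(z)|^2+\int_{B(z,r)}|u-u(z)|^2e^{-nc|w-z|^2}\Big).
\end{equation}
Hence $K(z)\le(1+C\eps)nc/\pi$.

Conversely, let $\eta$ be a cutoff equal to $1$ on $B(z,r)$ and supported in
$B(z,2r)$. The function $\eta e^{\mathcal P-\phi/2}$ has modulus $1$ at $z$ and
squared norm $(1+O(\eps))\pi/nc$. By Lemma \ref{dbar}, it differs from its
projection by $O(\eps n^{-1/2})$ in norm. By \eqref{pyth}, the difference is
$O(\eps)$ at $z$. Hence $K(z)\ge(1-C\eps)nc/\pi$.

Finally, apply \eqref{pyth} to the unit vector $\K(\cdot,z)/\sqrt{K(z)}$. By
the lower bound just proved, the last integral in \eqref{pyth} is $O(\eps)$. So
the two probability densities in the lemma differ by $O(\sqrt\eps)$ in
$L^1(B(z,r))$. The Gaussian has mass $O(\eps)$ outside this disk, so the same
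bound holds in $L^1(\C)$. \qed

\subsection*{Proof of Lemma \ref{local}}
Let $B_s$ be the disk of radius $s$ concentric with $B$. For $s<t$ with
$\bar B_t\subset\Int S$, put $d(s,t)=\|\1_{B_t^c}P\1_{B_s}\|$. Choose
$s<s'<t'<t$, and a smooth $\eta$ equal to $0$ on $B_{s'}$ and to $1$ off
$B_{t'}$. Then
\[
\1_{B_t^c}P\1_{B_s}=\1_{B_t^c}\big((1-P)\eta P-P\eta(1-P)\big)\1_{B_s}.
\]
Apply Lemma \ref{dbar} to the first term and to the adjoint of the second. This
gives $d(s,t)\lesssim n^{-1/2}(d(s,s')+d(t',t))$. Since $d\le1$, iteration
shows that $d(s,t)=O(n^{-j})$ for every $j$.

On a slightly larger disk $B'\supset\bar B$, write
$\phi-\phi'=2\re\mathcal H$ with $\mathcal H$ holomorphic. Conjugate $P'$ by a
unimodular function equal to $e^{i\im\mathcal H}$ on $B'$. The ranges of $P$
and $P'$ then both consist of holomorphic multiples of $e^{-\phi/2}$ on $B'$.

Let $\eta\in C_0^\infty(B')$ equal $1$ near $\bar B$. By the decay just proved,
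$\|(1-\eta)P\1_B\|=O(n^{-j})$. By the same decay and Lemma \ref{dbar} for $P'$,
$\|(1-P')\eta P\1_B\|=O(n^{-j})$. Thus $\|(1-P')P\1_B\|=O(n^{-j})$, and
likewise with $P$ and $P'$ interchanged. The lemma follows from the identity
$P-P'=(1-P')P-P'(1-P)$. \qed

\end{document}
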